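# All Gibbs states of area-tilted Brownian line ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider non-intersecting positive Brownian lines on ℝ, where line $i$ carries an area tilt $a_i$ and $0<a_1\le a_2\le\cdots$. With infinitely many lines, we show that a Gibbs state exists if and only if $\sum_k(ka_k)^{-1/3}<\infty$. We then classify all Gibbs states, for finitely or infinitely many lines, without assuming that the low lines are pinned to zero. The extremal states are parametrised by an upper semicontinuous floor and $2m$ asymptotic slopes, where $m$ is the multiplicity of the smallest tilt.

## 1. Introduction

### The model

Fix $N\in\{1,2,\dots,\infty\}$ and tilts $0<a_1\le a_2\le\cdots$. A configuration is a family of $N$ continuous functions $X^1>X^2>\dots>0$ on ℝ. It has an upper semicontinuous (u.s.c.) *floor* $h:\mathbb R\to[0,\infty)$.

* If $N<\infty$, the floor is a prescribed wall. We require $X^N>h$ and put $X^{N+1}=h$.
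* If $N=\infty$, the floor is $h=\inf_iX^i$, and it is not prescribed.

Let $I=[\ell,r]$. Take continuous functions $b_1,\dots,b_n\ge0$ on $I$, a u.s.c. function $g:I\to[-\infty,\infty)$, and vectors with $x_1>\dots>x_n>g(\ell)$ and $y_1>\dots>y_n>g(r)$. The *bridge ensemble* $\mathbf P_I^{b;x,y}[g]$ is the law of $n$ independent standard Brownian bridges from $x$ to $y$, reweighted by
$$\exp\Big(-\sum_i\int_Ib_iX^i\Big)\,\mathbf 1\{X^1>\dots>X^n>g\text{ on }I\}.$$
Let $\mathcal F_{n,I}=\sigma(X^i(t):i>n\text{ or }t\notin(\ell,r))$. A law on configurations is a *Gibbs state* if, for all finite $n\le N$ and all $I$, the conditional law of the top $n$ lines on $I$ given $\mathcal F_{n,I}$ is $\mathbf P_I^{a;X^{\le n}(\ell),X^{\le n}(r)}[X^{n+1}]$.

### Previous results

For geometric tilts $a_i=a_1\lambda^{i-1}$, $\lambda>1$, Caputo, Ioffe and Wachtel [3, 4] constructed a stationary Gibbs state with $N=\infty$. Caputo and Ganguly [2] proved that it is the only uniformly tight state that is "asymptotically pinned to zero". By Dini's lemma, this condition means $h\equiv0$ almost surely.

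The best classification I know of is due to Basu Roy Chowdhury, Caputo and Ganguly [1]. They assume $h\equiv0$, and either $N=1$ or $N=\infty$ with geometric tilts. They show that the extremal states are parametrised by two slopes $L,R\in[-\infty,\infty)$ of the top line, with $L+R<0$. They also predict, without proof, a $2N$-parameter family for $N$ equal tilts, the Dyson–Ferrari–Spohn model of [11]. Nonzero floors are mentioned in [2] and left for future work. The recent paper [8] proves exponential decay of correlations for large $\lambda$, again in the pinned geometric setting.

### New results

**Theorem 1.** *Let $N=\infty$. A Gibbs state exists if and only if*
$$\sum_{k\ge1}(ka_k)^{-1/3}<\infty.\tag{Σ}$$

For $a_k=k^\alpha$ the condition is $\alpha>2$.

Suppose now that $N<\infty$ or that (Σ) holds. Then $m=\#\{i:a_i=a_1\}$ is finite. Put $p(t)=a_1t^2/2$, and for $i\le m$ define
$$L_i=\lim_{t\to-\infty}\frac{X^i(t)-p(t)}{|t|},\qquad R_i=\lim_{t\to+\infty}\frac{X^i(t)-p(t)}{t}.\tag{1}$$
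Define $L_h,R_h$ in the same way, with $h$ in place of $X^i$ and $\limsup$ in place of $\lim$. A triple $(h,L,R)$ is *admissible* if $h:\mathbb R\to[0,\infty)$ is u.s.c., $L,R\in[-\infty,\infty)^m$, and
$$L_1\ge\dots\ge L_m\ge L_h,\qquad R_1\ge\dots\ge R_m\ge R_h,\qquad L_1+R_1<0 .$$
We write $\preceq$ for stochastic domination in the pointwise order.

**Theorem 2.** *Suppose that $N<\infty$ or that (Σ) holds.*

1. *Under every Gibbs state, almost surely the limits (1) exist and $(h,L,R)$ is admissible.*
2. *For every admissible triple, exactly one Gibbs state $\nu_{h,L,R}$ has that triple almost surely. These are precisely the extremal states. Every Gibbs state is their mixture with respect to the law of its triple.*
3. *$\nu_{h,L,R}\preceq\nu_{h',L',R'}$ if and only if $h\le h'$, $L\le L'$ and $R\le R'$.*

The classification theorems of [1] are special cases with $m=1$ and $h\equiv0$. Theorem 2 goes further in three ways.

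* It removes the pinning assumption. This is new even for geometric tilts.
* It covers every nondecreasing tilt sequence for which a Gibbs state exists.
* It allows several lines to follow the parabola $p$. The case $m=N$, $h\equiv0$ proves the prediction of [1] and gives the exact parameter range.

### Method

Uniqueness in [1, 2] rests on reverse couplings that use the geometric scales. We instead condition at one time and send only the other end of the interval to infinity. By affine invariance, a discrepancy $o(T)$ at time $T$ then has no effect. We alternate this conditioning between two times. This step resembles uniqueness proofs for equicontinuous Markov operators [12].

We also use the parabolic shift of [7], the curved maxima of [3], and a floor-removal device from [5]. Lemma 8 adapts arguments of [1].

## 2. Tools

We often use Dini's lemma in this form: if continuous functions $g_j$ decrease to $g$ on a compact set and $\phi>g$ is continuous, then eventually $g_j<\phi$.

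**(M) Monotonicity** [3, Lemma 1.2]. A bridge ensemble increases stochastically when $x,y,g$ increase or $b$ decreases. Conditioning it to stay below a continuous ceiling decreases it.

The cited statement has positive tilts and continuous nonnegative floors. Vertical translation and limits give our version. In particular, if continuous $g_j\downarrow g$, the corresponding laws converge in total variation by Dini's lemma.

To *resample* lines $k,\dots,n$ on $I$ is to condition on everything else. For upper bounds we always discard the resulting ceiling, using (M).

**(S) Shifts.** If $\phi\in C^2(I)$, subtracting $\phi$ from all lines subtracts $\phi$ from the floor and the boundary values, and replaces $b_i$ by $b_i-\phi''$. This is the Cameron–Martin formula.

**(E) Extremal decomposition.** A Gibbs state is extremal if and only if it is trivial on $\mathcal T=\bigcap_{n,I}\mathcal F_{n,I}$. Every Gibbs state is a mixture of extremal ones. See [6], and compare [9, Theorems 7.7 and 7.26].

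For $N=\infty$, the variables $\max_Jh=\inf_i\max_JX^i$, with $J$ a compact rational interval, are $\mathcal T$-measurable and determine $h$. So an extremal state has a deterministic floor.

**Matrix bridges.** Let $W$ be $n\times n$ Hermitian Brownian motion with standard Brownian diagonal entries. Let $H$ be its bridge from $0$ to $0$ on $[0,\tau]$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. The eigenvalues of $W$ are Brownian motions conditioned not to collide [10]. Consequently $\mathbf P^{0;x,y}_{[0,\tau]}[-\infty]$ converges weakly to the law of $\lambda$ as $x,y\to0$.

The standard bound $E\|W(1)\|^2\le Cn$, Doob's inequality and Gaussian concentration give
$$P\big(\max\|H\|>\sqrt\tau\,(C_0\sqrt n+u)\big)\le e^{-2u^2},\qquad u\ge0.\tag{2}$$
The representation $H(t)=(1-t/\tau)W(t/(1-t/\tau))$ gives, for every $\tau$ and $\varepsilon>0$,
$$\max_{t\le\tau}(\|H(t)\|-\varepsilon t)\preceq\zeta_\varepsilon:=\sup_{s\ge0}(\|W(s)\|-\varepsilon s)<\infty.\tag{3}$$
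The analogue of (3) holds for bridges in $\mathbb R^3$.

We say that a bridge ensemble has *data below* $\phi$ if $g\le\phi$, $x_1\le\phi(\ell)$ and $y_1\le\phi(r)$.

**Lemma 3.** *Let $X$ be a bridge ensemble of $n$ lines on $I$, and let $q$ be a quadratic.*

(a) *If all tilts are at most $q''$, $x_n\ge q(\ell)$ and $y_n\ge q(r)$, then $X\succeq q+\lambda$.*

(b) *If all tilts are at least $q''$, the data are below $q$, and $\tau\ge\max(|I|,1)$, then $Ee^{\max_I(X^1-q)}\le e^{C(\sqrt{n\tau}+\tau)}$ for an absolute constant $C$.*

*Proof.* (a) Remove the floor, raise the tilts to $q''$, and lower the boundary values to $q-\delta(1,\dots,n)$. Apply (M) and (S), and let $\delta\downarrow0$.

(b) By (S) and (M) we may take $q=0$, zero tilts and zero floor. We may also raise the boundary values to $c+\delta(n,\dots,1)$, where $c=\sqrt\tau(C_0\sqrt n+2)$. For small $\delta$, (2) shows that the ensemble without a floor stays positive with probability at least $1/2$. Letting $\delta\downarrow0$ gives
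$$P(\max(X^1-q)>c+u)\le2P(\max\|H\|\ge u).$$
Now integrate using (2). ∎

## 3. Upper bounds

In this section, assume $N<\infty$ or (Σ). When $N=\infty$, the terms in (Σ) decrease, so
$$\sum_j2^{2j/3}a_{2^j}^{-1/3}<\infty\qquad\text{and}\qquad a_n/n^2\to\infty.\tag{4}$$

**Lemma 4.** *Let a bridge ensemble of $n$ lines on $I$ have tilts at least $b>0$ and data below $0$. For every interval $J\subset I$ with $|J|\le b^{-2/3}$,*
$$E\exp\big(b^{1/3}\max_JX^1\big)\le e^{Cn^{2/3}},$$
*where $C$ is absolute.*

*Proof.* By Brownian scaling take $b=1$. Put $\tau=An^{1/3}$ with $A\ge1$, and $B=\tau^2/2$. For intervals of length at most $2\tau$, the bound in Lemma 3(b) is at most $\kappa=e^{C_1An^{2/3}}$. Fix an absolute $A$ so large that $\kappa e^{-B}\le1/2$.

Set $X^1=0$ outside $I$. Let $\Phi=\sup_tEe^{X^1(t)}$, which is finite by Lemma 3(b). For $t\in I$, let $q$ be the quadratic with $q''=1$ and $q(t\pm\tau)=\max(X^1(t\pm\tau),B)$. Then $q\ge0$ on $[t-\tau,t+\tau]$, and
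$$q(t)=\tfrac12\sum_\pm(X^1(t\pm\tau)-B)_+ .$$
Resampled on $I_t=I\cap[t-\tau,t+\tau]$, the ensemble has data below $q$. By Lemma 3(b) and convexity,
$$Ee^{X^1(t)}\le\kappa\,Ee^{q(t)}\le\kappa(1+e^{-B}\Phi)\le\kappa+\Phi/2 .$$
Hence $\Phi\le2\kappa$. Since $q$ is convex, the same resampling gives $Ee^{\max_{I_t}X^1}\le\kappa(e^B+2\Phi)\le e^{Cn^{2/3}}$. Finally, $J\subset I_t$ for any $t\in J$. ∎

Call $\phi$ *$b$-concave* if it is continuous and $\phi(t)-bt^2/2$ is concave. Put $\psi(t)=\sqrt{1+t^2}$, so that $|t|\le\psi\le1+|t|$ and $\psi''\le1$.

**Proposition 5.** *Let $\theta\in(0,1]$ and $\varepsilon>0$. There are finite constants $\delta_k=\delta_k(\theta,\varepsilon)$, tending to $0$ if $N=\infty$, with the following property. Let $X^k>\dots>X^n$ be a bridge ensemble on any $I$, with tilts $a_k,\dots,a_n$ and data below a $(1-\theta)a_k$-concave function $\phi$. Then*
$$E\max_I(X^k-\phi-\varepsilon\psi)_+\le\delta_k .$$

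*Proof.* Bernstein polynomials preserve concavity, so by uniform approximation from above we may assume $\phi\in C^2$. After subtracting $\phi$, the data are below $0$ and line $i$ has tilt at least $\theta a_i$. We may also assume $\varepsilon\le\theta a_1/2$.

Let block $j$ consist of the lines with $2^j\le i<2^{j+1}$. Write $Z_j$ for its top line and set
$$\xi_j=\max_I(Z_j-\varepsilon2^{-j}\psi)_+,$$
with $\xi_j=0$ beyond the last block. Put $\eta_j=\varepsilon2^{-j-1}$. Resample block $j$ and subtract $\xi_{j+1}+\eta_j\psi$. The result has at most $2^j$ lines, data below $0$, and tilts at least $\beta_j=\theta a_{2^j}/2$.

Let $Z$ be the top line of this ensemble. Cut $I$ at the multiples of $\beta_j^{-2/3}$ and apply Lemma 4 to each piece:
$$E\exp\big(\beta_j^{1/3}\max_I(Z-\eta_j\psi)_+\big)\le1+2e^{C2^{2j/3}}\sum_{l\ge0}e^{-l\eta_j\beta_j^{-1/3}}.$$
Jensen's inequality now gives
$$E\xi_j\le E\xi_{j+1}+\beta_j^{-1/3}\big(C'2^{2j/3}+\log(1+\beta_j^{1/3}/\eta_j)\big).$$
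These increments are summable by (4). For the logarithmic term, $\log(1+z)\le3z^{1/3}$ gives the bound $O(2^{j/3}\beta_j^{-2/9})=O(2^{-j/9})$. Take $\delta_k$ to be their sum over $j\ge\lfloor\log_2k\rfloor$ with $2^j\le N$. ∎

The next bound allows $\phi$ the full curvature $a_k$, provided it has a corner. Let $w_{\alpha,\beta}(t)$ equal $\alpha|t|$ for $t\le0$ and $\beta t$ for $t\ge0$.

**Proposition 6.** *Fix $k$ and $\gamma,\varepsilon>0$. There is a function $\rho$, with $\rho(u)\to0$ as $u\to\infty$, with the following property. Let*
$$\phi(t)=c+a_kt^2/2+w_{\alpha,\beta}(t),\qquad\alpha+\beta\le-\gamma.$$
*Let $X^k>\dots>X^n$ be a bridge ensemble on $[-U,U]$, $U\ge1$, with tilts $a_k,\dots,a_n$ and data below $\phi$. Then*
$$P\big(\max(X^k-\phi-\varepsilon|t|)>u\big)\le\rho(u).$$

*Proof.* First let $n=k$. By (M) we may take the floor to be $\phi$ and the boundary values to be $\phi+1$. By the Cameron–Martin formula, $V=X^k-\phi$ is a bridge from $1$ to $1$, conditioned to be positive and weighted by $e^{(\alpha+\beta)V(0)}$. By the reflection principle, the density of $V(0)$ is proportional to
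$$e^{(\alpha+\beta)v}e^{-v^2/U}\sinh^2(v/U),\qquad v>0.$$
Its ratio to $v^2e^{-\gamma v}$ is nonincreasing, because $\coth z-1/z\le z/3$ and $U\ge1$. So $V(0)$ is dominated by a Gamma variable of shape $3$ and rate $\gamma$.

Given $V(0)$, each half of $V$ is a three-dimensional Bessel bridge. It is therefore dominated by $\max(V(0),1)$ plus the norm of a bridge from $0$ to $0$ in $\mathbb R^3$. Now (3) proves the case $n=k$.

In general, let $k'$ be the first index with $a_{k'}>a_k$. If there is none, then $N<\infty$ and we put $k'=N+1$. Set $\eta=\min(\varepsilon,\gamma/4)/(k'-k+1)$, and read $X^i$ as the floor when $i>n$. We claim that for $i=k',k'-1,\dots,k$ the variables
$$\xi_i=\max\big(X^i-\phi-(k'-i+1)\eta|t|\big)_+$$
are tight, uniformly over the ensembles considered.

For $i>n$ they vanish. For $i=k'\le n$, apply Proposition 5 with $(1-\theta)a_{k'}=a_k$. For the remaining $i$, resample line $i$ alone. Its data lie below $\phi+\xi_{i+1}+(k'-i)\eta|t|$, which has the required form with $\gamma/2$ in place of $\gamma$. The one-line case completes the induction. ∎

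**Transfer to Gibbs states.** Let $\mu$ be a Gibbs state with deterministic floor $h$. Let $\phi$ and $I$ be as in Proposition 5 or 6, with $\phi>h$ on $I$. Put $\mathcal A=\{X^k\le\phi\text{ on }\partial I\}$. Then, respectively,
$$\mu\big(\mathcal A,\ \max_I(X^k-\phi-\varepsilon\psi)>u\big)\le\delta_k/u,\tag{5}$$
$$\mu\big(\mathcal A,\ \max_I(X^k-\phi-\varepsilon|t|)>u\big)\le\rho(u).\tag{6}$$
To see this, resample lines $k,\dots,n$ on the event $\mathcal A\cap\{X^{n+1}\le\phi\text{ on }I\}$. Take $n=N$ if $N<\infty$. Otherwise let $n\to\infty$ and use Dini's lemma.

## 4. Necessary conditions

**Lemma 7.** *If $N=\infty$ and a Gibbs state exists, then (Σ) holds.*

*Proof.* Put $\Phi_k=\sup_tEe^{-X^k(t)}\in(0,1]$. Resample the top $4k$ lines on $[t-\tau,t+\tau]$, and put $b=a_{4k}$. By Lemma 3(a), conditionally,
$$X^k(t)\succeq\tfrac12\big(X^{4k}(t-\tau)+X^{4k}(t+\tau)\big)-b\tau^2/2+\sqrt{\tau/2}\,\Lambda_k .$$
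Here $\Lambda_k$ is the $k$-th largest eigenvalue of an independent $4k\times4k$ matrix $W(1)$.

The variable $\Lambda_k$ is a $1$-Lipschitz function of a standard Gaussian vector. By the semicircle law and concentration, $E\Lambda_k\ge c\sqrt{2k}$ for some $c>0$ and all $k\ge k_0$. Gaussian concentration and the Cauchy–Schwarz inequality give
$$\Phi_k\le\Phi_{4k}\exp\big(b\tau^2/2-c\sqrt{k\tau}+\tau/4\big).$$
Choose $\tau=\delta k^{1/3}b^{-2/3}$. The exponent is then at most
$$k^{2/3}b^{-1/3}\big(\delta^2/2-c\sqrt\delta+\delta a_1^{-1/3}/4\big)\le-c'k^{2/3}a_{4k}^{-1/3},$$
with $c'>0$ for a small fixed $\delta$. Iterating along $k_j=4^jk_0$ gives
$$c'\sum_jk_j^{2/3}a_{k_{j+1}}^{-1/3}\le-\log\Phi_{k_0}<\infty.$$
By Cauchy condensation, this implies (Σ). ∎

From now on, assume $N<\infty$ or (Σ).

**Lemma 8.** *Under an extremal Gibbs state $\mu$, the limits (1) exist almost surely, and $(h,L,R)$ is deterministic and admissible.*

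*Proof.* Fix $i\le m$ and write $Y^i=X^i-p$. Take $c\in\mathbb R$, $\varepsilon>0$, $0<S<U$, and a finite set $D\subset[U,\infty)$. Let $\sigma$ be the largest $t\in D$ with $Y^i(t)>ct$, if there is one.

The event $\{\sigma=t\}$ belongs to $\mathcal F_{i,[0,t]}$. On it, Lemma 3(a) applies to the top $i$ lines with $q(s)=p(s)+cs$. By (3), the conditional probability that $Y^i(s)<(c-2\varepsilon)s$ for some $s\in[S,U]$ is at most $P(\zeta_\varepsilon\ge\varepsilon S)$.

Sum over $t$ and let $D$ increase to $\mathbb Q\cap[U,\infty)$. Then let $U\to\infty$, and then $S\to\infty$. This gives
$$\mu\Big(\limsup_{t\to\infty}Y^i(t)/t>c,\ \liminf_{t\to\infty}Y^i(t)/t<c-2\varepsilon\Big)=0 .$$
So $R_i$ exists in $[-\infty,\infty]$, and by time reversal so does $L_i$. The triple is deterministic by (E). The ordering conditions are immediate.

Write $Y=Y^1$. Resampling on $[-1,T]$ shows that $Y(0)$ conditionally dominates a Gaussian with mean $(TY(-1)+Y(T))/(T+1)$. If $R_1=\infty$, this mean tends to infinity almost surely as $T\to\infty$. That is impossible because $Y(0)$ is finite. Thus $R_1<\infty$, and likewise $L_1<\infty$.

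Suppose $L_1+R_1\ge0$, and fix $s>0$. Resample the top line on $[-T,0]$ and $[0,T]$; the two pieces are conditionally independent. Since $Y(0)\ge0$, the sum $Y(-s)+Y(s)$ dominates a Gaussian with mean $s(Y(-T)+Y(T))/T$ and variance $2s(1-s/T)$. Letting $T\to\infty$ gives $\mu(Y(-s)+Y(s)\ge0)\ge1/2$. Resampling on $[-s,s]$ then gives
$$\mu\big(Y(0)\ge\sqrt{s/2}\big)\ge\tfrac12P(\mathcal N(0,1)\ge1)$$
for every $s$, a contradiction. ∎

## 5. The comparison principle

**Proposition 9.** *Let $\mu,\mu'$ be extremal Gibbs states whose triples satisfy $h\le h'$, $L\le L'$ and $R\le R'$. Then $\mu\preceq\mu'$.*

Throughout this section, $X\sim\mu$ and $X'\sim\mu'$ are independent. Let $\mathsf S$ be the set of nonincreasing nonnegative sequences of length $N$, with the supremum metric. It is separable, because such infinite sequences converge. Put
$$d(x,x')=\sup_i(x_i-x_i')_+,\qquad D_t=d(X(t),X'(t)).$$
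The function $d$ satisfies the triangle inequality.

### Low lines and distant times

**Lemma 10.** *If $N=\infty$, then $\max_I(X^n-X'^n)_+\to0$ in probability for every compact $I$.*

*Proof.* Take $I=[-T,T]$ and $J=[-T-1,T+1]$. Define $\hat h_n$ by letting $\hat h_n-a_nt^2/2$ be the least concave majorant of $h-a_nt^2/2$ on $J$.

Since $h$ is bounded and u.s.c. on $J$, the function $\hat h_n$ is continuous and equals $h$ on $\partial J$. On each component of the open set $\{\hat h_n>h\}$, it is a quadratic with second derivative $a_n$ that agrees with $h$ at both ends. It is nonnegative at the midpoint, so the component has length
$$\tau\le\tau_n:=\big(8\max_Jh/a_n\big)^{1/2}.$$
By (4), $n\tau_n\to0$. Fix $\varepsilon\in(0,1)$.

*Lower bound for $X'^n$.* Where $\hat h_n=h$, we have $X'^n\ge\hat h_n$. On a component of length $\tau$, apply Lemma 3(a) to the top $n$ lines with $q=\hat h_n$. For large $n$, (2) bounds the probability that $X'^n<\hat h_n-\varepsilon$ somewhere on the component by $e^{-\varepsilon^2/(2\tau)}\le8\tau^2/\varepsilon^4$. Summing over components,
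$$\mu'\big(\max_J(\hat h_n-X'^n)>\varepsilon\big)\le8|J|\tau_n/\varepsilon^4\to0 .$$

*Upper bound for $X^n$.* Choose $K>1+\max_Jh$ with $\mu(\max_JX^1>K)\le\varepsilon$. Put $\theta=\varepsilon/K$ and
$$\phi=(1-\theta)\hat h_n+\theta K+K(|t|-T)_+^2 .$$
Then $\phi>h$ on $J$, $\phi\ge K$ on $\partial J$, and $\phi\le\hat h_n+\varepsilon$ on $I$. Once $\theta a_n\ge4K$, the function $\phi$ is $(1-\theta/2)a_n$-concave. By (5),
$$\mu\big(\max_I(X^n-\hat h_n)>2\varepsilon+\varepsilon\psi(T)\big)\le\varepsilon+\delta_n(\theta/2,\varepsilon)/\varepsilon .$$
Let $n\to\infty$ and then $\varepsilon\to0$. ∎

**Lemma 11.** *There are deterministic times $T_M\to+\infty$ such that $D_{T_M}/T_M\to0$ in probability. The same holds towards $-\infty$.*

*Proof.* Let $k$ be the first index $i\le m$ with $R_i=-\infty$, or $k=m+1$ if there is none. For $i<k$, the slopes $R_i\le R_i'$ are finite, so $(X^i(t)-X'^i(t))_+/t\to0$ almost surely. This proves the lemma if $k>N$.

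Otherwise, $(X^k(t)-a_kt^2/2)/t\to-\infty$ almost surely. For $k=m+1$, this follows from $a_k>a_1$ and $R_1<\infty$. So $f(t)=h(t)-a_kt^2/2$ satisfies $f(t)/t\to-\infty$.

For $M\in\mathbb N$, let $T_M$ maximise the u.s.c. function $f(t)+Mt$ on $[0,\infty)$, and let $c_M$ be the maximum. Then $c_M/M\to\infty$. Since $f$ is bounded above on $[0,\infty)$, also $T_M\to\infty$. Set
$$\phi_M(t)=1+c_M+a_kt^2/2+w_{M-1,-M}(t).$$
On $[0,\infty)$ we have $\phi_M\ge h+1$, with equality at $T_M$.

Since $L_h\le L_1<\infty$, the following holds for every large $M$. First, $\phi_M>h$ on all of ℝ. Second, almost surely $X^k(\pm U)\le\phi_M(\pm U)$ for all large $U$. Apply (6) with $\gamma=1$ and let $U\to\infty$:
$$\mu\big(X^k(T_M)>h(T_M)+1+2\varepsilon T_M\big)\le\rho(\varepsilon T_M).$$
The function $\rho$ does not depend on $M$, so the right side tends to $0$. Finally, $X^i-X'^i\le X^k-h$ for every $i\ge k$. Time reversal gives the statement at $-\infty$. ∎

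### Conditioning on a single time

Fix $s<u$. A *test function* is a bounded function $F$ of $X(t_1),\dots,X(t_l)\in\mathsf S$, with all $t_j\in[s,u]$, such that for all arguments
$$F(Z)-F(Z')\le\max_jd(Z(t_j),Z'(t_j)).$$
Let $\Pi_v$ and $\Pi_v'$ denote conditional expectation given all the lines at time $v$, under $\mu$ and $\mu'$ respectively.

**Lemma 12.** *Let $F$ be a test function and $v\in\{s,u\}$. There is a test function $\tilde F$, depending only on time $v$, such that*
$$\Pi_vF\le\tilde F\quad\mu\text{-a.s.},\qquad\tilde F\le\Pi_v'F\quad\mu'\text{-a.s.}$$

*Proof.* By time reversal take $v=s$. Let $T>u$, $I=[s,T]$ and $\eta_n=\max_I(X^{n+1}-X'^{n+1})_+$. Resample the top $n$ lines of both configurations on $I$. The boundary values and floor for $X$ exceed those for $X'$ by at most the affine function
$$t\mapsto D_s+\eta_n+\frac{t-s}{T-s}D_T .$$
By (S) and (M), the resampled lines can be coupled to satisfy the same bound throughout $I$. The lines with $i>n$ satisfy $X^i-X'^i\le X^{n+1}-h$. Therefore
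$$\mu(F\mid\mathcal F_{n,I})(X)-\mu'(F\mid\mathcal F_{n,I})(X')\le D_s+e_{n,T},\tag{7}$$
where
$$e_{n,T}=\min\Big\{2\|F\|_\infty,\ \frac{u-s}{T-s}D_T+\eta_n+\max_j\big(X^{n+1}(t_j)-h(t_j)\big)\Big\}.$$

If $N<\infty$, take $n=N$, so that the last two summands vanish. If $N=\infty$, they tend to $0$ in probability as $n\to\infty$, by Lemma 10 and the definition of $h$. Then let $T\to\infty$ along the times of Lemma 11. This makes $Ee_{n,T}$ arbitrarily small.

Write $\Pi_sF=G(X(s))$ and $\Pi_s'F=G'(X'(s))$. Conditioning (7) on $(X(s),X'(s))$ and passing to the limit gives
$$G(X(s))\le G'(X'(s))+d(X(s),X'(s))\quad\text{a.s.}$$
Let $\pi'$ be the law of $X'(s)$, and define for every $x\in\mathsf S$
$$f(x)=\min\Big\{\|F\|_\infty,\ \operatorname*{ess\,inf}_{x'\sim\pi'}\big(G'(x')+d(x,x')\big)\Big\}.$$
The triangle inequality gives $f(x)-f(y)\le d(x,y)$. Independence and Fubini's theorem give $G(X(s))\le f(X(s))$ almost surely.

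Also, $f(x')\le G'(x')$ whenever $(x',G'(x'))$ lies in the support of the law of $(X'(s),G'(X'(s)))$. This holds for $\pi'$-almost every $x'$, because $\mathsf S\times\mathbb R$ is separable. Take $\tilde F(Z)=f(Z(s))$. ∎

**Lemma 13.** (a) *Under an extremal state, a square-integrable variable that is almost surely a function of $X(s)$, and almost surely a function of $X(u)$, is constant.*

(b) *The essential infimum of $D_s$ is $0$.*

*Proof.* Choose $I$ with $s$ in its interior and $u\notin I$. Given $\mathcal F_{n,I}$, the vector $X^{\le n}(s)$ has a density on
$$\mathcal C_n=\{x_1>\dots>x_n>X^{n+1}(s)\}.$$
This density is strictly positive, since it is proportional to Gaussian kernels times the two positive partition functions on either side of $s$.

(a) Write the variable as $G(X(s))$; by truncation we may assume it is bounded. It agrees almost surely with an $\mathcal F_{n,I}$-measurable variable. Hence, almost surely, $G(\,\cdot\,,X^{>n}(s))$ is Lebesgue-a.e. constant on $\mathcal C_n$. If $N<\infty$, taking $n=N$ finishes the proof.

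If $N=\infty$, average over $\mathcal C_n$ against a normalised Gaussian weight. This gives measurable functions $G_n$ with $G(X(s))=G_n(X^{>n}(s))$ almost surely. The variable $\limsup_nG_n(X^{>n}(s))$ is $\mathcal T$-measurable, and hence constant.

(b) Given $\varepsilon>0$, choose $n$ with $\mu(X^{n+1}(s)<h(s)+\varepsilon)>0$. By positivity of the density, $\mu(X^1(s)<h(s)+\varepsilon)>0$. On this event $D_s\le\varepsilon$, because every line of $X'$ lies above $h$. ∎

*Proof of Proposition 9.* Let $F$ be a test function. Apply Lemma 12 alternately at $u$ and at $s$. Since conditional expectations preserve order, we obtain test functions $F_j$, depending only on time $s$, with
$$(\Pi_s\Pi_u)^jF(X)\le F_j(X)\le F_j(X')+D_s\le(\Pi_s'\Pi_u')^jF(X')+D_s\quad\text{a.s.}$$

By von Neumann's alternating projection theorem, powers of a product of two orthogonal projections converge strongly to the projection onto the intersection of their ranges. By Lemma 13(a), this intersection consists of the constants, for both $\mu$ and $\mu'$. Thus $\mu(F)\le\mu'(F)+D_s$ almost surely. Lemma 13(b) now gives $\mu(F)\le\mu'(F)$.

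Since $s,u$ are arbitrary, this inequality holds for all bounded increasing Lipschitz functions of finitely many values $X^i(t)$. So all finite-dimensional marginals are stochastically ordered. Couplings of $\mu$ and $\mu'$ form a weakly compact set, so some coupling is ordered at all rational times. By continuity of the paths, it is ordered at all times. ∎

## 6. Existence

We need a compactness lemma. Fix $k$ and $S>0$, and put $I_j=[-S-j,S+j]$. Let $\mathbb W$ be the law of $k$ independent Brownian motions on $I_0$ with independent standard Gaussian starting points.

**Lemma 14.** *For every $K$ there is a constant $C_K$ with the following property. Every bridge ensemble $P$ on $I_2$ with tilts $a_1,\dots,a_k$, floor $g\ge0$ and data below $K$ satisfies*
$$P\big(X|_{I_0}\in A,\ \max_{I_2}X^1\le K\big)\le C_K\mathbb W(A)\quad\text{for all Borel }A.$$

*Proof.* Let $Q$ be the same ensemble with the floor set to $-\infty$ in the interior of $I_1$. Then $P=Q(\,\cdot\mid X^k>g\text{ on }I_1)$. Apply Lemma 3(a) with $q(t)=a_k(t^2-(S+2)^2)/2$. It shows that the conditioning event has $Q$-probability at least
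$$c=\Pr(q+\lambda_k>K\text{ on }I_1).$$
This constant is positive because the matrix bridge has full support. So it suffices to bound $Q(X|_{I_0}\in A,\ 0\le X\le K\text{ on }I_1)$.

Under $Q$, the lines resampled on $I_1$ have law $\mathbf P^{a;x,y}_{I_1}[-\infty]$. Only $x,y\in[0,K]^k$ matter. On nonnegative paths, the density of this law with respect to $\mathbf P^{0;x,y}_{I_1}[-\infty]$ is at most $1/Z$, where $Z$ is the untilted expectation of $\exp(-\sum_ia_i\int_{I_1}X^i)$. Raising $x,y$ to a fixed vector and using (M) bounds $Z$ below uniformly.

Let $\mathsf k_t(x,y)$ be the determinant of the matrix of heat kernels from $x_i$ to $y_j$ in time $t$. By the Karlin–McGregor formula, the untilted law restricted to $I_0$ has density at most
$$\frac{\mathsf k_1(x,X(-S))\,\mathsf k_1(X(S),y)}{\mathsf k_{2S+2}(x,y)}\tag{8}$$
with respect to Wiener measure with Lebesgue-distributed starting point. The Harish-Chandra–Itzykson–Zuber formula states that
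$$\mathsf k_t(x,y)=c_{k,t}\,\Delta(x)\Delta(y)\int_{\mathrm U(k)}e^{-\|\operatorname{diag}x-V(\operatorname{diag}y)V^*\|_{HS}^2/(2t)}\,dV,$$
where $\Delta(x)=\prod_{i<j}(x_i-x_j)$. On bounded sets the integral is bounded above and away from zero. The factors $\Delta(x)\Delta(y)$ cancel in (8), so (8) is bounded when all its arguments lie in $[0,K]^k$. The Gaussian starting density is bounded below on that set. ∎

**Proposition 15.** *Every admissible triple is the almost sure triple of some Gibbs state.*

*Proof.* Put $L_i=R_i=-\infty$ for $i>m$. For integers $U\ge m$, let $\mu_U$ be the bridge ensemble of $\min(U,N)$ lines on $[-U,U]$ with tilts $a_i$, floor $h$, and boundary values
$$x_i=\max\{h(-U),\,p(U)+L_iU\}+1/i,\qquad y_i=\max\{h(U),\,p(U)+R_iU\}+1/i .$$

*Step 1: uniform bounds.* Fix $k\le m$ and real numbers $\alpha>L_k$, $\beta>R_k$ with $\alpha+\beta<0$. Since $\alpha>L_h$ and $\beta>R_h$, there is $c\ge1$ such that $\phi=c+p+w_{\alpha,\beta}\ge h+1$ on ℝ. The lines of index at least $k$ have data below $\phi$. By Proposition 6,
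$$\mu_U\big(\max(X^k-\phi-\varepsilon|t|)>u\big)\le\rho(u).\tag{9}$$
If $R_k$ is finite, resample the top $k$ lines on $[0,U]$. Lemma 3(a) and (3) give
$$\mu_U\Big(\max_{[0,U]}\big(p(t)+(R_k-\varepsilon)t-X^k(t)\big)>u\Big)\le P(\zeta_\varepsilon>u).\tag{10}$$
The analogous bound holds on the left.

*Step 2: the limit.* By (9) with $k=1$, the maximum of $X^1$ on any compact interval is tight. For any finite $k\le N$, any $S$, and large $U$, resampling and Lemma 14 give
$$\mu_U(X^{\le k}|_{I_0}\in A)\le C_K\mathbb W(A)+\mu_U\big(\max_{I_2}X^1>K\big).$$
So these marginals have uniformly integrable densities with respect to $\mathbb W$.

Call a function *local* if it depends on finitely many lines on a compact interval. The Dunford–Pettis theorem, diagonal extraction and Kolmogorov's extension theorem give a law $\nu$ and a subsequence along which $\mu_U(F)\to\nu(F)$ for every bounded *measurable* local $F$.

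In particular, under $\nu$ the lines are strictly ordered and lie strictly above $h$. The resampling kernels map bounded measurable local functions to such functions. Each kernel preserves $\mu_U$ for large $U$, so it preserves $\nu$. Hence $\nu$ is a Gibbs state.

*Step 3: the slopes.* The bounds (9) and (10) pass to $\nu$ on every compact interval, and therefore on ℝ and $[0,\infty)$ respectively. Let $u\to\infty$, and then $\varepsilon\downarrow0$, $\alpha\downarrow L_k$ and $\beta\downarrow R_k$. This shows that the slopes of line $k$ are $L_k$ and $R_k$ almost surely.

*Step 4: the floor, when $N=\infty$.* We know that $\inf_iX^i\ge h$. Let $I$ be a compact interval and $J$ its closed $\eta$-neighbourhood. Choose $K$ with $\mu_U(\max_JX^1>K)\le\varepsilon$ for all large $U$. Put
$$\phi(t)=\max_Jh+K\eta^{-2}\operatorname{dist}(t,I)^2 .$$
This function is at least $h$ on $J$ and at least $K$ on $\partial J$. It is $(a_k/2)$-concave for large $k$. Apply Proposition 5 on $J$ under $\mu_U$ and pass to the limit:
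$$\nu\Big(\max_I(X^k-\varepsilon\psi)>\max_Jh+\varepsilon\Big)\le\varepsilon+\delta_k(\tfrac12,\varepsilon)/\varepsilon .$$
Let $k\to\infty$ and then $\varepsilon\to0$. Almost surely, $\inf_iX^i\le\max_Jh$ on $I$, simultaneously for all rational $I$ and $\eta$. Since $h$ is u.s.c., it follows that $\inf_iX^i=h$. ∎

## 7. Proofs of the theorems

*Proof of Theorem 1.* Necessity is Lemma 7. Sufficiency is Proposition 15, with $h\equiv0$ and all slopes equal to $-\infty$. ∎

*Proof of Theorem 2.* Part 1 follows from Lemma 8 and (E).

Applying Proposition 9 in both directions shows that at most one extremal state has a given triple. If a Gibbs state has a deterministic triple, then almost all its extremal components have that triple. They therefore coincide, and the state is itself extremal. Together with Proposition 15, Lemma 8 and (E), this proves part 2.

In part 3, sufficiency is Proposition 9. Necessity follows by reading off the two triples in an ordered coupling. For $N<\infty$, the wall $h(s)$ is recovered as the essential infimum of $X^N(s)$, by the positivity of the density in the proof of Lemma 13. ∎

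**Corollary 16.** *A Gibbs state is stationary if and only if all its slopes are almost surely $-\infty$ and its floor is a stationary process. In particular, when $N<\infty$ or (Σ) holds, exactly one stationary Gibbs state has floor $0$.*

*Proof.* Replacing $X$ by $X(\cdot-s)$ sends the triple to $(h(\cdot-s),L+a_1s,R-a_1s)$. By Theorem 2, a state is stationary exactly when the law of its triple is invariant under these maps. The only translation-invariant probability measure on $[-\infty,\infty)$ is the point mass at $-\infty$. ∎
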